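# The Γ-limit of the surface–director and Peletier–Röger bilayer energies in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lussardi and Röger proved a liminf inequality for bending energies of surfaces with a director field, as a step towards the three-dimensional Peletier–Röger bilayer model. We determine the complete Γ-limit of both families of energies in $\mathbb R^3$. It equals $\int(\frac14H^2-\frac16K)$ on integral curvature varifolds satisfying an explicit non-crossing condition (and having even density, for the bilayer model), and it is $+\infty$ elsewhere. In particular we prove the compactness and liminf conjecture of Lussardi, Peletier and Röger, and we do so in every dimension. We also show that almost minimizing bilayers in $\mathbb R^3$ converge to round spheres.

## 1. Introduction

A *closed hypersurface* $S\subset\mathbb R^n$ is compact, embedded and without boundary. It may be disconnected or empty, and it bounds a bounded open set. Write $\mu_S=\mathcal H^{n-1}\llcorner S$. For a square matrix $L$ put
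$$Q(L)=\tfrac16(\operatorname{tr}L)^2+\tfrac1{12}|L|^2 .$$
On symmetric $3\times3$ matrices this is the form $\frac14(\operatorname{tr}L)^2-\frac16\operatorname{tr}\operatorname{cof}L$ of [LR]. On the second fundamental form of a surface it equals $\frac14H^2-\frac16K$.

**The director energy.** Let $\mathcal M$ be the set of pairs $(S,\theta)$, where $S\subset\mathbb R^3$ is a closed $C^2$ surface with outer normal $\nu$, and $\theta:S\to\mathbb S^2$ is Lipschitz with $\theta\cdot\nu>0$. Let $L$ be the extension of $D\theta$ defined by $L\theta=0$, and set
$$\mathcal Q_\varepsilon(S,\theta)=\int\Big[\varepsilon^{-2}\Big(\frac1{\theta\cdot\nu}-1\Big)+Q(L)\Big]d\mu_S .$$
In [LR], $L$ is required to be symmetric. Our results hold with or without this requirement.

**The bilayer energy.** Fix $M>0$. Let $\mathcal K_\varepsilon$ be the set of pairs of disjoint Borel sets $U,V\subset\mathbb R^n$ with $|U|=|V|=\varepsilon M$. The tail and head densities are $u=\varepsilon^{-1}1_U$ and $v=\varepsilon^{-1}1_V$. With $W_1$ the Monge–Kantorovich distance, the energy of [PR, LPR] is
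$$\mathcal G_\varepsilon(U,V)=\varepsilon^{-2}\big(\operatorname{Per}(U)+\varepsilon^{-2}W_1(1_U,1_V)-2\varepsilon^{-1}|U|\big).$$

### Previous results

To my knowledge the best previous results are the following.

- For $n=2$, Peletier and Röger [PR] proved that $\mathcal G_\varepsilon$ Γ-converges to an elastica energy on systems of curves without transversal crossings. See [BM] for the varifold description of such systems.
- For $n=3$, Lussardi, Peletier and Röger [LPR] proved a lower estimate at fixed $\varepsilon$ and constructed recovery sequences for smooth surfaces. They conjectured compactness and the liminf inequality, with curvature varifolds of even density as limits [LPR, Conjecture 2.4].
- Lussardi and Röger [LR] treated the simplified energy $\mathcal Q_\varepsilon$. They showed that limits are integral curvature varifolds and that the liminf inequality holds. The Γ-limit was thereby known only at regular surfaces. Fuchs and Röger [FR] still describe the three-dimensional analysis as partial.
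- Rupp and Scharrer [RS] proved strong smooth approximation of integral curvature 2-varifolds with Willmore energy below $8\pi$.

### New results

We identify an integral $(n-1)$-varifold with its weight $\mu=\vartheta\mathcal H^{n-1}\llcorner R$. Let $\nu$ be a measurable unit normal and $P=\mathrm{Id}-\nu\otimes\nu$.

Let $\mathcal C$ be the class of such $\mu$ of finite mass that admit a symmetric matrix field $L\in L^2(\mu)$ with $L\nu=0$ and
$$\int\big[P\nabla_x\psi+L\nabla_\xi\psi-H\psi\,\nu\big](x,\nu(x))\,d\mu(x)=0,\qquad H=\operatorname{tr}L,\tag{1}$$
for every $C^1$ function $\psi(x,\xi)$ that is even in $\xi$ and compactly supported in $x$.

This is Hutchinson's identity with $A_{ijk}=-L_{ij}\nu_k-L_{ik}\nu_j$. Thus $\mu$ is a curvature varifold, and $L$ is unique once $\nu$ is chosen [Hu]. It changes sign with $\nu$. Put
$$\mathcal E(\mu)=\int Q(L)\,d\mu .$$
For $n=3$ this is the limit energy of [LR].

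For $n=3$, let $\mathcal A$ be the class of $\mu\in\mathcal C$ for which some $0\le g\in L^2(\mu)$ satisfies
$$|\nu(x)\times\nu(y)|^2\le|x-y|\,\big(g(x)+g(y)\big)\quad\text{for }\mu\otimes\mu\text{-a.e. }(x,y).\tag{NC}$$

The class $\mathcal A$ is strictly smaller than $\mathcal C$. For two transversally intersecting spheres, the integral of $|\nu(x)\times\nu(y)|^4$ over $\{|x-y|<r\}$ is of order $r^3$, whereas (NC) would make it $O(r^4)$.

We write $\mu_j\rightharpoonup\mu$ for convergence against $C_c$ functions with bounded total masses. *Narrow* convergence is convergence against bounded continuous functions. Throughout, $\varepsilon_j\to0$.

**Theorem 1 (approximation).** *A measure $\mu$ on $\mathbb R^3$ belongs to $\mathcal A$ if and only if $\mu_{S_j}\rightharpoonup\mu$ for some closed $C^2$ surfaces with $\sup_j\mathcal E(\mu_{S_j})<\infty$. In that case there are smooth closed surfaces $\Sigma_j$, contained in a fixed ball, with $\mu_{\Sigma_j}\to\mu$ narrowly and $\mathcal E(\mu_{\Sigma_j})\to\mathcal E(\mu)$.*

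**Theorem 2 (director energy).**

*(a) If $(S_j,\theta_j)\in\mathcal M$, $\mu_{S_j}\rightharpoonup\mu$ and $\liminf\mathcal Q_{\varepsilon_j}(S_j,\theta_j)<\infty$, then $\mu\in\mathcal A$ and $\mathcal E(\mu)\le\liminf\mathcal Q_{\varepsilon_j}(S_j,\theta_j)$.*

*(b) For every $\mu\in\mathcal A$ there are $(S_j,\theta_j)\in\mathcal M$ with $\mu_{S_j}\to\mu$ narrowly and $\mathcal Q_{\varepsilon_j}(S_j,\theta_j)\to\mathcal E(\mu)$.*

**Theorem 3 (bilayer energy).** *Let $n\ge2$.*

*(a) Let $(U_j,V_j)\in\mathcal K_{\varepsilon_j}$ have bounded energy. Along a subsequence, $u_j$ and $v_j$ converge to a common limit $\mu$ in the sense of $\rightharpoonup$. Along any such subsequence,*
$$\mu/2\in\mathcal C\qquad\text{and}\qquad\mathcal E(\mu)\le\liminf\mathcal G_{\varepsilon_j}(U_j,V_j).$$
*If $n=3$, then $\mu/2\in\mathcal A$.*

*(b) Let $\mu$ have mass $M$. Suppose that $\mu=2\mu_\Sigma$ for a smooth closed hypersurface $\Sigma$, or that $n=3$ and $\mu/2\in\mathcal A$. Then there are $(U_j,V_j)\in\mathcal K_{\varepsilon_j}$ with $u_j,v_j\to\mu$ narrowly and $\mathcal G_{\varepsilon_j}(U_j,V_j)\to\mathcal E(\mu)$.*

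So in $\mathbb R^3$ both Γ-limits are identified at every measure, in the narrow topology. Theorem 3(a) proves the conjecture of [LPR]. For $n\ge4$ we do not identify the Γ-limit at nonsmooth varifolds.

**Corollary 4 (ground states).** *For $n=3$, $\inf_{\mathcal K_\varepsilon}\mathcal G_\varepsilon\to20\pi/3$. If $\mathcal G_{\varepsilon_j}(U_j,V_j)\to20\pi/3$, then suitable translates of $u_j$ converge narrowly to $2\mu_\Sigma$, where $\Sigma$ is a round sphere of area $M/2$.*

## 2. A closure theorem

Let $\delta_i$ denote the components of the tangential gradient $\nabla_S$. On a closed $C^2$ hypersurface, Stokes' theorem gives
$$\int(\nu_k\delta_iF-\nu_i\delta_kF)\,d\mu_S=0\qquad\text{for Lipschitz }F.\tag{2}$$
No curvature of $S$ appears in this formula.

Consider closed $C^2$ hypersurfaces $S_j=\partial U_j\subset\mathbb R^n$, where $U_j$ is bounded and $\nu_j$ is its inner or its outer normal. Let $\theta_j:S_j\to\overline B_1$ be Lipschitz and let $L_j$ be a matrix field on $S_j$. Put $\mu_j=\mu_{S_j}$ and $(A_j)_{ki}=\delta_i(\theta_j)_k$, so that $A_j\nu_j=0$. We call the sequence *tame* if
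$$\sup_j\int(1+|A_j|^2)\,d\mu_j<\infty,\qquad\int\big(|\theta_j-\nu_j|^2+|L_j-A_j|\big)d\mu_j\to0 .$$

**Proposition 5.** *If the sequence is tame and $\mu_j\rightharpoonup\mu$, then $\mu\in\mathcal C$, and for every open set $O$,*
$$\int_OQ(L)\,d\mu\le\liminf\int_OQ(L_j)\,d\mu_j.$$
*If moreover $|U_j|\to0$, then $\mu/2\in\mathcal C$.*

*Proof.* Pass to a subsequence realizing the liminf. We may assume that $(x,\nu_j)_\#\mu_j\rightharpoonup W$ on $\mathbb R^n\times\mathbb S^{n-1}$, and that $(x,\nu_j)_\#(A_j\mu_j)\rightharpoonup AW$ with $A\in L^2(W)$. Disintegrate $W=\mu\otimes W_x$. For continuous $F$ with compact support in $x$, tameness gives
$$\int F(x,\theta_j,\nu_j)\,(1,A_j)\,d\mu_j\to\int F(x,\xi,\xi)\,(1,A)\,dW.\tag{3}$$
In particular $A\xi=0$ holds $W$-a.e.

*Integrality.* For $e\in\mathbb S^{n-1}$ and $0<s<\frac12$, let $\Delta$ be the spherical cap $\{|\xi-e|<s\}$. Let $T_j^s$ be the current of integration over $S_j\cap\{|\theta_j-e|<s\}$. By slicing [Si, §28], $T_j^s$ is an integral current for a.e. $s$, and
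$$\int_0^{1/2}\mathbf M(\partial T_j^s)\,ds\le\int|A_j|\,d\mu_j\le C.$$

Hence, for a.e. $s$, we have $\liminf_j\mathbf M(\partial T_j^s)<\infty$ and $W(\mathbb R^n\times\partial\Delta)=0$. For such $s$, the currents $T_j^s$ converge to the Hodge dual of the vector measure $m_\Delta\mu$, where
$$m_\Delta(x)=\int_\Delta\xi\,dW_x(\xi).$$
By the Federer–Fleming closure theorem this limit is integer rectifiable.

Choose a countable base of the sphere consisting of such caps. We have $|m_\Delta(x)|\ge\frac12W_x(\Delta)$, and $m_\Delta/|m_\Delta|\in\Delta$ wherever $W_x(\Delta)>0$. Finitely many caps cover the sphere, so $\mu=\vartheta\mathcal H^{n-1}\llcorner R$ is rectifiable.

For $\mu$-a.e. $x$ and every cap in the base, $\vartheta(x)m_\Delta(x)\in\mathbb Z\nu(x)$. Therefore caps avoiding $\pm\nu(x)$ are $W_x$-null. Using small caps around $\pm\nu(x)$, we obtain
$$\vartheta W_x=k_+\delta_{\nu(x)}+k_-\delta_{-\nu(x)},\qquad k_\pm(x)\in\mathbb N_0.\tag{4}$$
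So $\mu$ is integral. If $|U_j|\to0$, then $\nu_j\mu_j=\pm D1_{U_j}\rightharpoonup0$. Hence $k_+=k_-$ and $\vartheta$ is even.

*Curvature.* Let $\psi(x,\xi)$ be $C^1$ and compactly supported in $x$. Drop the index $j$ and put $Z=\nabla_S[\psi(x,\theta)]=P\nabla_x\psi+A^T\nabla_\xi\psi$. Applying (2) to $F=\theta_k\psi(x,\theta)$ and summing over $k$ gives
$$\int\big[\psi A^T\nu+(\theta\cdot\nu)Z-(\psi\operatorname{tr}A+\theta\cdot Z)\nu\big]d\mu_S=0.$$
By (3) and $A\xi=0$, the limit of this identity is
$$\int\big[\psi A^T\xi+(\mathrm{Id}-\xi\otimes\xi)\nabla_x\psi+A^T\nabla_\xi\psi-(\operatorname{tr}A)\psi\,\xi\big]dW=0.\tag{5}$$
Taking $\psi=(|\xi|^2-1)\varphi(x,\xi)$ shows that $A^T\xi=0$.

Next apply (2) to $F=\theta_l\psi(x,\theta)$ and sum cyclically over $(i,k,l)$. The terms containing $Z$ add up to a $3\times3$ minor of $(Z,\nu,\theta)$, which tends to zero in $L^1$. Thus
$$\sum_{\rm cyc}(\xi_kA_{li}-\xi_iA_{lk})=0\qquad W\text{-a.e.}$$
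Contracting with $\xi_k$ gives $A_{li}=A_{il}$.

Define $L(x)=\vartheta^{-1}\big(k_+A(x,\nu)-k_-A(x,-\nu)\big)$. For even $\psi$, (5) becomes (1). So $\mu\in\mathcal C$.

*Lower bound.* By convexity, $\int_OQ(L)\,d\mu\le\int_{O\times\mathbb S^{n-1}}Q(A)\,dW$. Let $Q(\cdot,\cdot)$ be the bilinear form of $Q$. For a matrix field $\Phi\in C_c(O\times\mathbb S^{n-1})$, integrate the inequality $Q(L_j)\ge2Q(L_j,\Phi)-Q(\Phi)$, with $\Phi$ evaluated at $(x,\nu_j)$. Let $j\to\infty$, and then let $\Phi\to1_OA$ in $L^2(W)$. ∎

## 3. A non-crossing inequality

The next lemma is a geometric version of Glaeser's inequality $|w'|^2\le2w\|w''\|_\infty$ for $w\ge0$ [G]. Its form is modelled on the maximal function inequalities of [MS, Ha].

**Lemma 6.** *Let $S\subset\mathbb R^3$ be a closed $C^2$ surface and $\theta\in C^1(S;\mathbb R^3)$. There are functions $g,h\ge0$ such that*
$$|\nu(x)\times\nu(y)|^2\le|x-y|\big(g(x)+g(y)\big)+h(x)^2+h(y)^2\qquad\text{for all }x,y\in S,$$
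*with $\|g\|_{L^2}\le C\|\nabla_S\theta\|_{L^2}$ and $\|h\|_{L^2}\le C\|\theta-\nu\|_{L^2}$. The constant $C$ is absolute.*

*Proof.* For $a=1,2,3$, the $C^1$ tangent field $X_a=\mathbf e_a\times\nu$ is divergence free by (2). Its flow $\Phi^a_t$ therefore preserves area. It also preserves the coordinate $x_a$. By Wiener's dominated ergodic theorem [W], the operator
$$F^*(x)=\max_a\sup_{T\ne0}\frac1T\int_0^T|F|(\Phi_t^ax)\,dt$$
is bounded on $L^2(S)$ by an absolute constant. Put
$$g_1=|\nabla_S\theta|^*,\qquad h_1=|\theta-\nu|^*,\qquad g_2=g_1^*,\qquad h_2=h_1^*.$$
By lower semicontinuity, $g_1\le g_2$ and $|\theta-\nu|\le h_1\le h_2$ everywhere.

Along an orbit $z(t)=\Phi^a_tx$ we have $|\theta(z(t))-\theta(x)|\le|t|g_1(x)$. Hence
$$|\nu(z(t))-\nu(x)|\le|\theta-\nu|(z(t))+h_1(x)+|t|g_1(x),\tag{6}$$
and by integration
$$|z(t)-x-tX_a(x)|\le|t|\big(2h_1(x)+|t|g_1(x)\big).\tag{7}$$

*Step 1: points with $x_a=y_a$.* Put $\beta=|\mathbf e_a\cdot(\nu(x)\times\nu(y))|$, $\bar g=g_1(x)+g_1(y)$ and $\bar h=h_1(x)+h_1(y)$. We claim that
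$$\beta\le2\bar h+2\sqrt{|x-y|\,\bar g}.\tag{8}$$
Otherwise there is $T>0$ with $|x-y|+2T\bar h+T^2\bar g<\beta T$. Consider the maps
$$F(t,s)=\Phi^a_tx-\Phi^a_sy,\qquad F_0(t,s)=tX_a(x)-sX_a(y)$$
from $[-T,T]^2$ to the plane $\mathbf e_a^\perp$. Since $|X_a(x)\times X_a(y)|=\beta$, we have $|F_0|\ge\beta T$ on the boundary of the square. By (7), $|F-F_0|<\beta T$.

So $F$ has no zero on the boundary, and by degree theory it has an interior zero $(t_0,s_0)$. As $S$ is embedded, the two orbits pass through the same point of $S$. Therefore $F(t_0+\tau,s_0+\tau)=0$ for all $\tau$. This produces a zero on the boundary, a contradiction.

*Step 2: arbitrary points.* Let $r=|x-y|>0$ and
$$\kappa=h_2(x)+h_2(y)+\sqrt{r\,(g_2(x)+g_2(y))}.$$
It suffices to prove $|\nu(x)\times\nu(y)|\le C\kappa$. We may assume that $\kappa\le1/100$ and $\nu(x)\times\nu(y)\neq0$.

Choose $a$ with $|\mathbf e_a\cdot(\nu(x)\times\nu(y))|\ge|\nu(x)\times\nu(y)|/\sqrt3$. Then $\nu_a(x)^2\le\frac23$, so $|\mathbf e_a\cdot X_b(x)|\ge1/\sqrt6$ for some $b$. By (7), the $a$-th coordinate of $z(t)=\Phi^b_tx$, $|t|\le6r$, takes every value in $[x_a-2r,x_a+2r]$. There is an analogous orbit $\tilde z$ through $y$. Both orbits therefore reach every level in $[x_a-r,x_a+r]$.

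By Chebyshev's inequality, the times $|t|\le6r$ with $g_1(z(t))>25g_2(x)$ form a set of measure at most $12r/25$. The same holds for $h_1$, and for both functions along $\tilde z$. The orbits are 1-Lipschitz, so these four sets account for a set of levels of measure at most $48r/25<2r$.

Choosing any other level, we find points $x',y'$ on the two orbits with $x'_a=y'_a$ and $|x'-y'|\le13r$. They satisfy $g_1(x')\le25g_2(x)$ and $h_1(x')\le25h_2(x)$, and likewise for $y'$. By (6),
$$|\nu(x')-\nu(x)|+|\nu(y')-\nu(y)|\le C\kappa.$$
Applying (8) to $x',y'$ completes the proof. ∎

**Corollary 7.** *If $n=3$, the limit $\mu$ in Proposition 5 belongs to $\mathcal A$.*

*Proof.* Apply Lemma 6 to $C^1$ approximations of $\theta_j$ in $W^{1,2}(S_j)$. We obtain $g_j$ bounded in $L^2(\mu_j)$ and $h_j$ with $\int h_j^2\,d\mu_j\to0$. Along a subsequence, $g_j\mu_j\rightharpoonup g\mu$ with $g\in L^2(\mu)$.

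Integrate the inequality of the lemma against $\varphi\,d\mu_j\otimes d\mu_j$, where $0\le\varphi\in C_c(\mathbb R^6)$. Products of weakly convergent measures converge, so by (4) the limit inequality gives (NC). ∎

## 4. Smooth approximation

**Proposition 8.** *For $\mu\in\mathcal A$, the set $Y=\operatorname{spt}\mu$ is compact. For small $r>0$ there are smooth closed surfaces $\Sigma_r$ in the $r$-neighbourhood of $Y$ such that $\mu_{\Sigma_r}\rightharpoonup\mu$ and $\mathcal E(\mu_{\Sigma_r})\to\mathcal E(\mu)$ as $r\to0$.*

We write $\mu=|Df|$ locally, with $f$ integer valued, and take the half-integer level sets of a mollification of $f$. The argument draws on the lifting of VMO maps [BN] and on the smoothing of critical Sobolev maps [SU].

*Proof.* Constants may depend on $\mu$. By (1), $\mu$ has mean curvature in $L^2$. Simon's monotonicity formula [KS, Appendix A] shows that the density is at least 1 on $Y$, and that
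$$s^{-2}\mu(B_s(x))\le Cr^{-2}\mu(B_r(x))+C\int_{B_r(x)}H^2d\mu\qquad(0<s\le r).$$
Letting $r\to\infty$ gives $\mu(B_s(x))\le Cs^2$ for all $x$ and $s$. The last integral is therefore uniformly small for small $r$. Letting $s\to0$ then gives $\mu(B_r(x))\ge cr^2$ for $x\in Y$ and $r\le1$.

In particular $Y$ is compact, and the maximal operator
$$\mathsf MF(x)=\sup_{r\le1}r^{-2}\int_{B_r(x)}|F|\,d\mu$$
is bounded on $L^2(\mu)$.

Let $\eta$ be a smooth, radially nonincreasing mollifier on $\mathbb R^3$ with $\{\eta>0\}=B_1$. Put $\eta_r=r^{-3}\eta(\cdot/r)$ and
$$w_r=\eta_r*\mu,\qquad T_rF=\frac{\eta_r*(F\mu)}{w_r}\quad\text{on }\{w_r>0\}.$$
Then $w_r\le C/r$ everywhere, and $w_r\ge c/r$ on $Y$.

**Step 1: local orientation.** For $x\in Y$ put $\alpha(x,r)=r^{-1}\int_{B_r(x)}g\,d\mu$. Then $\alpha(x,r)\le r\mathsf Mg(x)$. Also $\alpha(x,r)\le C\|g\|_{L^2(B_r(x))}$, which tends to zero uniformly as $r\to0$.

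By (NC) there is a line $\ell(x,r)=\mathbb Re$, with $|e|=1$, such that
$$r^{-2}\int_{B_r(x)}|\nu\times e|^2d\mu\le C\alpha(x,r).$$
Comparing two such lines with $\ell(x,3r)$ gives
$$\angle\big(\ell(x,r),\ell(y,r')\big)^2\le C\alpha(x,3r)\quad\text{for }x,y\in Y,\ |x-y|\le2r,\ r'\in\{r,r/2\}.\tag{9}$$
Fix $r_0\le\frac13$ so that these angles are less than $\pi/10$ for $r\le r_0$. Put $r_k=2^{-k}r_0$.

Let $B=B_{r_0}(x_0)$ with $x_0\in Y$, and orient $\ell(x_0,r_0)$. For $x\in Y\cap B$, let $e_0(x)$ be the unit vector in $\ell(x,r_0)$ closest to this orientation. Inductively, let $e_{k+1}(x)$ be the unit vector in $\ell(x,r_{k+1})$ closest to $e_k(x)$.

If $|x-y|\le2r_k$, then $\angle(e_k(x),e_k(y))<\pi/10$. Indeed, by induction this angle is less than $3\pi/10$, so it equals the angle between the two lines. Thus (9) yields
$$|e_{k+1}(x)-e_k(x)|^2+|e_k(x)-e_k(y)|^2\le Cr_k\mathsf Mg(x)\qquad(|x-y|\le2r_k).$$

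Hence $\lim_ke_k(x)$ exists where $\mathsf Mg(x)<\infty$. At Lebesgue points of $P$ this limit is a unit normal. From now on $\nu$ denotes this normal in $B$. Summing the geometric series and choosing $r_k<|x-y|\le2r_k$, we get
$$|\nu(x)-\nu(y)|^2\le|x-y|\big(G(x)+G(y)\big),\qquad G=C\,\mathsf Mg\in L^2(\mu).\tag{10}$$
In particular $\nu$ is measurable.

For two such balls $B,B'$, the fields $e_0,e_0'$ agree up to sign on $Y\cap B\cap B'$. The sign is constant, because each field oscillates by less than $\pi/10$. So $\nu'=\pm\nu$ there, with a single sign.

**Step 2: in $B$, identity (1) holds without the evenness assumption.** Let $\psi$ have compact $x$-support in $B$. For small $r$, on the intersection of this support with $Y$, we have
$$|\nabla T_r\nu|\le C/r,\qquad|T_r\nu-\nu|^2\le Cr(G+\mathsf MG).$$
So the subset $N_r$ on which $\nu\cdot T_r\nu\le\frac12$ satisfies $\mu(N_r)\le Cr^2$.

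Take a smooth $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[\frac12,\infty)$. Test (1) with the even function
$$\psi(x,\xi)\chi(\xi\cdot T_r\nu(x))+\psi(x,-\xi)\chi(-\xi\cdot T_r\nu(x)),$$
cut off away from $Y$. Outside $N_r$ the integrand is that of $\psi$. On $N_r$ it is bounded by $C(r^{-1}+|L|)$. Letting $r\to0$ proves the claim.

Taking $\psi=\varphi(x)\xi_k$ with $\varphi\in C_c^1(B)$, we obtain
$$-\int\partial_i\varphi\,\nu_k\,d\mu=\int\big[\varphi(L_{ik}-H\nu_i\nu_k)-(\nu\cdot\nabla\varphi)\nu_i\nu_k\big]d\mu.\tag{11}$$

**Step 3: the surfaces.** The right side of (11) is symmetric in $i,k$. So $\nu\mu$ is curl free in $B$, and $\nu\mu=Df$ for some $f\in BV(B)$.

Since $\mu$ is integral, $Df$ consists only of a jump part, and the jumps are integers. The BV chain rule [AFP, Theorem 3.96] gives $De^{2\pi if}=0$. After adding a constant, $f$ is integer valued. On overlaps of two balls, $f'=\pm f+k$ with $k\in\mathbb Z$.

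For $r<r_0/10$ put $f_r=\eta_r*f$ on $B_{r_0/2}(x_0)$. The sets
$$\{f_r\in\tfrac12+\mathbb Z\}$$
agree on overlaps. Moreover $f_r$ is integer valued at distance at least $r$ from $Y$. So these sets glue to a compact set $\Sigma_r$ in the $r$-neighbourhood of $Y$.

We use the weighted Poincaré inequality
$$\iint\eta(y)\eta(z)|F(y)-F(z)|\,dy\,dz\le C\int\eta\,d|DF|.$$
To prove it, bound $\eta(y)\eta(z)$ by $C\min(\eta(y),\eta(z))$, and integrate in $s$ the Poincaré inequality on the balls $\{\eta>s\}$. For $x\in\Sigma_r$, its rescaled version gives
$$\tfrac12\le\int\eta_r(x-y)|f(y)-f_r(x)|\,dy\le Crw_r(x).$$
Thus $w_r\ge c/r$ on $\Sigma_r$. Next define
$$\omega_r(x)=r^{-4}\iint_{B_r(x)^2}|\nu(y)-\nu(z)|^2d\mu(y)\,d\mu(z).$$
This does not depend on the local orientation. By (10),
$$\omega_r(x)\le Cr^{-1}\int_{B_r(x)}G\,d\mu,\tag{12}$$
so $\omega_r\to0$ uniformly.

On $\Sigma_r$ we have $\nabla f_r=w_rT_r\nu$, and the variance $1-|T_r\nu|^2$ is at most $C\omega_r$. So $|\nabla f_r|\ge c/r$ there for small $r$. Hence $\Sigma_r$ is a smooth closed surface. Its local unit normal $n_r=T_r\nu/|T_r\nu|$ satisfies
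$$r^{-2}\int_{B_r(x)}|\nu-n_r(x)|^2d\mu\le C\omega_r(x).\tag{13}$$

**Step 4: convergence of the measures.** Write $\mu_r=\mu_{\Sigma_r}$. We have $|\nabla f_r|\le C/r$ and $|D^2f_r|\le C/r^2$. Hence, in a ball of radius $cr$ around any of its points, $\Sigma_r$ lies in a graph with bounded Lipschitz constant. It follows that $\mu_r(B_r(y))\le Cr^2$ for all $y$. Jensen's inequality and Fubini's theorem now give
$$\|T_rF\|_{L^p(\mu_r)}\le C\|F\|_{L^p(\mu)}\qquad(p=1,2).\tag{14}$$

For continuous $F$, $T_rF-F\to0$ uniformly on $\Sigma_r$. So every weak limit point $\mu'$ of $\mu_r$ satisfies $\mu'\le C\mu$. By (14) and density, $(T_rF)\mu_r\rightharpoonup F\mu'$ along the subsequence, for all $F\in L^1(\mu)$. In particular $n_r\mu_r\rightharpoonup\nu\mu'$ locally.

On the other hand, $n_r\mu_r=D\hat f_r$, where $\hat f_r$ is the integer nearest to $f_r$. Since $|\hat f_r-f|\le2|f_r-f|$, we have $n_r\mu_r\rightharpoonup Df=\nu\mu$. Therefore $\mu'=\mu$. Using (14) and density once more,
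$$\|T_rF\|_{L^2(\mu_r)}\to\|F\|_{L^2(\mu)}\qquad\text{for all }F\in L^2(\mu).\tag{15}$$

**Step 5: $\|\omega_r/r\|_{L^2(\mu_r)}\to0$.** By Menne's theorem [Me], an integral varifold with locally bounded first variation is covered, up to a null set, by countably many $C^2$ submanifolds. Also $\nu$ is approximately continuous $\mu$-a.e. So for $\mu$-a.e. $x$ there is $C_x$ such that the set
$$N_x=\{y:|\nu(y)-\nu(x)|>C_x|y-x|\}$$
has $\mu$-density zero at $x$. If $x$ is also a Lebesgue point of $G$, then (10) gives
$$\int_{B_r(x)}|\nu-\nu(x)|^2d\mu\le CC_x^2r^4+r\int_{N_x\cap B_r(x)}(G(x)+G)\,d\mu=o(r^3).$$

Hence $\omega_r/r\to0$ $\mu$-a.e. By (12), $\omega_r/r\le C\mathsf MG$, so the convergence holds in $L^2(\mu)$. Finally $\omega_r\le16\,T_r\omega_{2r}$ on $\Sigma_r$, and (14) proves the claim.

**Step 6: convergence of the energy.** Let $x\in\Sigma_r$ and $P_r=\mathrm{Id}-n_r(x)\otimes n_r(x)$. The second fundamental form of $\Sigma_r$ at $x$ is $L_r=P_rD^2f_rP_r/|\nabla f_r|$. The matrix $D^2f_r(x)$ is given by (11) with $\varphi=\eta_r(x-\cdot)$.

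Since $L\nu=0$ and $|P_r\nu|\le|\nu-n_r(x)|$,
$$|P_r(L-H\nu\otimes\nu)P_r-L|\le C|L|\,|\nu-n_r(x)|.$$
By (13), the last term of (11) contributes at most $C\omega_r/r$ to $|L_r|$. As $\sqrt Q$ is a norm, we obtain for every $N>0$
$$|T_r\nu|\sqrt{Q(L_r)}\le T_r\big(\sqrt{Q(L)}\big)+C\,T_r\big(|L|1_{\{|L|>N\}}\big)+CN\sqrt{\omega_r}+C\omega_r/r.$$

Take $L^2(\mu_r)$ norms. Let $r\to0$, using (15) and Step 5, and then let $N\to\infty$. This gives $\limsup\mathcal E(\mu_r)\le\mathcal E(\mu)$. The reverse inequality is Proposition 5 with the outer normal as director. ∎

**Proof of Theorems 1 and 2.** Closed $C^2$ surfaces with bounded area and energy form a tame sequence, with $\theta_j=\nu_j$ and $L_j=A_j$. So Theorem 1 follows from Corollary 7 and Proposition 8. Theorem 2(b) follows by taking the outer normal of $\Sigma_j$ as director.

For Theorem 2(a), pass to a subsequence realizing the liminf. We have
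$$\frac1{\theta_j\cdot\nu_j}-1\ge\tfrac12|\theta_j-\nu_j|^2,\qquad A_j=L_j(\mathrm{Id}-\nu_j\otimes\nu_j),\qquad|L_j-A_j|=|L_j(\nu_j-\theta_j)|.$$
So the sequence is tame, and Proposition 5 and Corollary 7 apply. ∎

## 5. The lower bound for bilayers

The parametrization by transport rays, the mass coordinates and the use of a fifth derivative come from [PR, LPR]. The Lipschitz property of ray directions goes back to [CFM]. We give proofs valid in every dimension.

**Lemma 9.** *Let $L$ be symmetric with eigenvalues $0,\lambda_1,\dots,\lambda_{n-1}$, and let $H=\operatorname{tr}L$. Let $I\ni0$ be an open interval on which all $1+t\lambda_i$ are positive. Put $J(t)=\prod_i(1+t\lambda_i)$ and $m(t)=\int_0^tJ$, with inverse $t(m)$. Then*
$$t(m)=m-\tfrac12Hm^2+2Q(L)m^3+O(m^4).\tag{16}$$
*If $m(I)\supset(-h,h)$ with $h>0$, then*
$$I\supset(-h/n,h/n)\qquad\text{and}\qquad\int_0^h\big(t(m)-t(-m)\big)dm\ge h^2+Q(L)h^4.$$

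*Proof.* Put $a_i=\lambda_i/(1+t\lambda_i)$ and $p_k=\sum_ia_i^k$. Then $dJ/dt=p_1J$ and $dp_k/dt=-kp_{k+1}$. Repeated differentiation of $t'=1/J$ gives
$$t''=-p_1J^{-2},\qquad t'''=(2p_1^2+p_2)J^{-3},\qquad t^{(4)}=-(6p_1^3+7p_1p_2+2p_3)J^{-4},$$
$$J^5t^{(5)}=24p_1^4+7p_2^2+\sum_ia_i^2\big(46p_1^2+22p_1a_i+6a_i^2\big)\ge0.$$
Since $t'''(0)=12Q(L)$, we get (16). Taylor's formula gives $t(m)-t(-m)\ge2m+4Q(L)m^3$ for $0\le m<h$, which proves the integral inequality.

For the inclusion, we may assume $H\le0$ by symmetry. Then $J(t)\le e^{tH}\le1$ for positive $t\in I$, so $\sup I\ge h$. Hence $\lambda_i\ge-1/h$, and $J(-s)\le(1+s/h)^{n-1}$ for $s>0$ with $-s\in I$. If $\inf I>-h/n$, then
$$h\le\int_0^{h/n}(1+s/h)^{n-1}ds<(e-1)h/n<h,$$
a contradiction. ∎

**Proposition 10.** *Let $U\subset\mathbb R^n$ be bounded and open, with smooth boundary $S$ and inner normal $\nu$. Let $0\le w\le1-1_U$ have bounded support and $\int w=|U|$. Then there is a Borel set $E\subset S$ carrying a unit vector field $\theta$, a function $h>0$ and a symmetric matrix field $L$, with $c:=\theta\cdot\nu>0$ and $L\theta=0$, such that:*

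*(i) for each $\delta>0$, $\theta$ is $3n/\delta$-Lipschitz on $\{h\ge\delta\}$, and its approximate differential is $L|_{TS}$ almost everywhere;*

*(ii) $W_1(1_U,w)\ge\int_Ec\,(h^2+Q(L)h^4)\,d\mu_S$;*

*(iii) $\big|\int_U\varphi-\int_E\varphi\,c\,h\,d\mu_S\big|\le\operatorname{Lip}(\varphi)\,W_1(1_U,w)$ for every Lipschitz $\varphi$.*

*Proof.* Let $\gamma$ be an optimal plan. By Kantorovich duality there is a 1-Lipschitz $\phi$ on $\mathbb R^n$ with $\phi(x)-\phi(y)=|x-y|$ for $\gamma$-a.e. $(x,y)$.

*Ray directions.* Let $Z_\delta$ be the closed set of points $x$ such that $\phi(x+\delta e)-\phi(x-\delta e)=2\delta$ for some unit vector $e$. Put $Z=\bigcup_{\delta>0}Z_\delta$. Comparing $\phi(y)$ with $\phi(x\pm\delta e)$ gives
$$|\phi(y)-\phi(x)-e\cdot(y-x)|\le|y-x|^2/(2\delta)\qquad(x\in Z_\delta,\ y\in\mathbb R^n).$$
So $e=\nabla\phi(x)=:\theta(x)$.

For $x,x'\in Z_\delta$, apply this estimate to the pairs $(x,x')$, $(x,y)$ and $(x',y)$, where $|y-x'|=|x-x'|$. It follows that $\theta$ is $3/\delta$-Lipschitz on $Z_\delta$.

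By Whitney's extension theorem, $\theta$ agrees on $S\cap Z_\delta$ with the gradient of a $C^{1,1}$ function. The restriction of that function to $S$ has symmetric second derivatives a.e. Therefore, at a.e. $p\in S\cap Z$, the approximate differential $D\theta:T_pS\to\theta^\perp$ exists and satisfies
$$D\theta\,\tau\cdot\tau'=D\theta\,\tau'\cdot\tau\qquad(\tau,\tau'\in T_pS).\tag{17}$$

*The Jacobian.* For $p\in S\cap Z$ put $\Psi(p,t)=p+t\theta(p)$. Let $I(p)$ be the interior of the interval $\{t:\phi(\Psi(p,t))=\phi(p)+t\}$. For $t\in I(p)$ we have $\Psi(p,t)\in Z$ and $\theta(\Psi(p,t))=\theta(p)$.

Fix rationals $a<0<b$, and let $p,p'$ belong to the set $\{[a,b]\subset I(\cdot)\}$. For $t\in(a,b)$ and $t'$ near $t$, the Lipschitz bound gives
$$|\theta(p')-\theta(p)|\le C_{a,b,t}\,|\Psi(p',t')-\Psi(p,t)|.$$
Differentiate at density points of these countably many sets. For a.e. $p$ and every $t\in I(p)$ we obtain
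$$|D\theta\,\tau|\le C_{p,t}\,|\tau+tD\theta\,\tau+s\theta|\qquad(\tau\in T_pS,\ s\in\mathbb R).\tag{18}$$

If $c(p)=0$, take $t=0$, $\tau=\theta$ and $s=-1$ in (18). Then $D\theta\,\theta=0$, so the Jacobian of $\Psi$ vanishes at $(p,t)$ for all $t$.

Let $E=\{p\in S\cap Z:c(p)>0\}$, discarding null sets as needed. On $E$, extend $D\theta$ to a matrix $L$ by $L\theta=0$. By (17) and $L^T\theta=0$, the matrix $L$ is symmetric. Moreover
$$D\Psi(\tau,s)=(\mathrm{Id}+tL)(\tau+s\theta).$$
By (18), $\mathrm{Id}+tL$ is invertible for all $t\in I(p)$, and hence positive definite there. The Jacobian of $\Psi$ is therefore $c(p)J_p(t)$, in the notation of Lemma 9.

*Mass balance.* For $\gamma$-a.e. $(x,y)$ we have $x\in U$ and $y\notin\overline U$. Let $p$ be the first point of $S$ on the segment from $x$ to $y$. Then $p\in Z$, $c(p)\ge0$, and
$$x=\Psi(p,t),\qquad y=\Psi(p,s),\qquad s<0<t,\qquad(s,t)\subset I(p).$$

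For $p\in E$ let $l(p)=\sup\{t\in I(p):t>0,\ \Psi(p,(0,t))\subset U\}$, and put $h(p)=\int_0^{l(p)}J_p$. The map $\Psi$ is injective on
$$D=\{(p,t):p\in E,\ 0<t<l(p)\},$$
because $p$ is the first exit point from $x=\Psi(p,t)$ in the direction $-\theta(x)$.

Since $\Psi$ is countably Lipschitz, it maps null sets to null sets. By the area formula it also maps $\{c=0\}\times\mathbb R$ to a null set. The first marginal of $\gamma$ is $1_U\,dx$. So $(p,t)\in D$ holds $\gamma$-a.e., and $\Psi(D)$ is almost all of $U$. By the area formula, the distribution of $(p,t)$ under $\gamma$ is
$$1_D\,c\,J_p(t)\,dt\,d\mu_S .$$
In particular, $p$ has distribution $c\,h\,\mu_S\llcorner E$. Since $|x-p|\le|x-y|$, this proves (iii).

For a Borel set $N\subset E\times\mathbb R$, the bound $w\le1$ gives
$$\gamma\{(p,s)\in N\}\le|\Psi(N)|\le\int_Nc\,|J_p(s)|\,ds\,d\mu_S.$$
So $(p,s)$ has distribution $\beta(p,s)\,c\,J_p(s)\,ds\,d\mu_S$. Here $0\le\beta\le1$, and $\beta$ vanishes unless $s<0$ and $s\in I(p)$. The two distributions have the same $p$-marginal. Hence $\int\beta J_p\,ds=h(p)$ for a.e. $p\in E$, and thus $m_p(I(p))\supset(-h,h)$.

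Lemma 9 now gives $p\in Z_{h(p)/n}$, which proves (i).

Under these constraints, $\int(-s)\beta J_p\,ds$ is smallest when $\beta$ is the indicator function of an interval ending at 0. Therefore
$$W_1(1_U,w)=\int(t-s)\,d\gamma\ge\int_Ec\int_0^h\big(t_p(m)-t_p(-m)\big)dm\,d\mu_S,$$
and Lemma 9 gives (ii). ∎

**Proposition 11.** *Let $(U_j,V_j)\in\mathcal K_{\varepsilon_j}$ have bounded energy. There is a tame sequence $(S_j,\theta_j,L_j)$, with $S_j=\partial U_j'$ smooth and $|U_j'|\to0$, such that*
$$\int Q(L_j)\,d\mu_j\le\mathcal G_{\varepsilon_j}(U_j,V_j)+o(1).$$
*Moreover $u_j-\mu_j\to0$ and $v_j-\mu_j\to0$ uniformly on test functions with $|\varphi|\le1$ and $\operatorname{Lip}\varphi\le1$.*

*Proof. Reduction to smooth sets.* Fix $j$ and drop the index. Let $\gamma$ be an optimal plan from $1_U$ to $1_V$. Choose bounded smooth open sets $U^k$ with $|U^k\triangle U|\to0$ and $\operatorname{Per}(U^k)\to\operatorname{Per}(U)$.

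Restrict $\gamma$ to $U^k\times(B_k\setminus U^k)$, and call the marginal densities $f_k$ and $w_k$. The untransported density $r_k=1_{U^k}-f_k\ge0$ has mass tending to zero.

Tile $\mathbb R^n$ by cubes of volume $3|U|$. For large $k$, the free capacity $1-1_{U^k}-w_k\geq0$ has integral at least $|U^k|-\int w_k=\int r_k$ over each cube. So within each cube we can transport $r_k$ onto a fraction of the free capacity. The total additional cost tends to zero.

Taking $k$ large, we obtain a pair $(U',w)$ as in Proposition 10. Its energy, computed with $w$ in place of $1_V$, is at most $\mathcal G_\varepsilon(U,V)+1/j$, and $|U'\triangle U|\le\varepsilon/j$.

*The energy estimate.* Apply Proposition 10 to $(U',w)$. Put $\rho=h/\varepsilon$, and set $c$, $\rho$ and $L$ to zero on $S\setminus E$. By (ii), and (iii) with $\varphi=1$,
$$\int\Big[\frac{1-c}{\varepsilon^2}+\frac{c(\rho-1)^2}{\varepsilon^2}+c\rho^4Q(L)\Big]d\mu_S\le\mathcal G_\varepsilon(U,V)+\frac1j.\tag{19}$$

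The energy bound also gives $\mu_S(\mathbb R^n)\le C$ and $W_1(1_{U'},w)+W_1(1_U,1_V)\le C\varepsilon^2$. By (19), $\int|c\rho-1|\,d\mu_S\to0$. Together with (iii), these facts prove the assertions on $u_j$ and $v_j$.

*The director.* Let $E_0=\{c\ge\frac12,\ \rho\ge\frac12\}$. By (19),
$$\mu_S(S\setminus E_0)\le C\varepsilon^2,\qquad\int_{E_0}|L|^2d\mu_S\le C.$$
By (i), $\theta$ is $6n/\varepsilon$-Lipschitz on $E_0$. Extend it by Kirszbraun's theorem and project onto $\overline B_1$. This gives a $6n/\varepsilon$-Lipschitz map $\theta_j:S\to\overline B_1$.

Almost everywhere on $E_0$ we have $A_j=LP$. On $S\setminus E_0$ we have $|A_j|\le C/\varepsilon$, which is compensated by the measure of that set. Hence
$$\int|A_j|^2d\mu_S\le C,\qquad\int|\theta_j-\nu|^2d\mu_S\le C\varepsilon^2.$$

Put $L_j=1_{E_0}\sqrt c\,\min(\rho,1)^2L$. Then $Q(L_j)\le c\rho^4Q(L)$, so (19) gives the energy inequality. On $E_0$,
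$$|L_j-A_j|\le\big(1-c+2|\rho-1|+|\theta-\nu|\big)|L|.$$
It follows that $\int|L_j-A_j|\,d\mu_S\le C\varepsilon$, and the sequence is tame. ∎

**Proof of Theorem 3(a).** The measures $u_j$ have mass $M$, so a subsequence converges. Now apply Propositions 11 and 5, and Corollary 7 if $n=3$. Condition (NC) is unchanged when $\mu$ is halved. ∎

## 6. The upper bound for bilayers

**Proof of Theorem 3(b).** First let $\mu=2\mu_\Sigma$ with $\Sigma$ smooth. For $n=3$ this case is [LPR, Theorem 2.5]; the following argument works for all $n$.

Let $L$ be the second fundamental form of $\Sigma$. Near $\Sigma$, use the coordinates $(p,m)\mapsto p+t_p(m)\nu(p)$ given by Lemma 9. In these coordinates Lebesgue measure is $dm\,d\mu_\Sigma$. Put $m_0=-\varepsilon^2H(p)$ and
$$U=\{|m|<\varepsilon\},\qquad V=\{|m+m_0|<2\varepsilon\}\setminus U.$$
For small $\varepsilon$ we have $(U,V)\in\mathcal K_\varepsilon$, and $u,v\to\mu$ narrowly.

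The two parts of $\partial U$ are normal graphs with gradient $O(\varepsilon^2)$. By (16),
$$J_p(t_p(m))=1/t_p'(m)=1+Hm+(H^2-6Q(L))m^2+O(m^3).$$
Therefore
$$\operatorname{Per}(U)=\int\big[2+\varepsilon^2(2H^2-12Q(L))\big]d\mu_\Sigma+O(\varepsilon^3).$$

On each normal line, translate the $m$-interval $(m_0,\varepsilon)$ onto $(\varepsilon,2\varepsilon-m_0)$, and $(-\varepsilon,m_0)$ onto $(-2\varepsilon-m_0,-\varepsilon)$. Put
$$\Theta(m)=\int_0^mt_p=\tfrac12m^2-\tfrac16Hm^3+\tfrac12Q(L)m^4+O(m^5).$$
The cost on this line is
$$\begin{aligned}&\Theta(2\varepsilon-m_0)+\Theta(-2\varepsilon-m_0)-2\Theta(\varepsilon)-2\Theta(-\varepsilon)+2\Theta(m_0)\\&\qquad=2\varepsilon^2+2m_0^2+4H\varepsilon^2m_0+14Q(L)\varepsilon^4+O(\varepsilon^5)\\&\qquad=2\varepsilon^2+\big(14Q(L)-2H^2\big)\varepsilon^4+O(\varepsilon^5).\end{aligned}$$
Adding the two contributions gives $\mathcal G_\varepsilon(U,V)\le2\mathcal E(\mu_\Sigma)+O(\varepsilon)$. Part (a) gives the matching lower bound.

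Now let $n=3$ and $\mu/2\in\mathcal A$. Approximate $\mu/2$ by Theorem 1. Dilate the approximating surfaces, by factors tending to 1, so that their area is exactly $M/2$. This does not change $\mathcal E$. A diagonal argument completes the proof. ∎

## 7. Ground states

**Proof of Corollary 4.** Let $L^\circ$ be the trace-free second fundamental form, so that $Q(L)=\frac5{24}H^2+\frac1{12}|L^\circ|^2$. Willmore's inequality gives $\int H^2\ge16\pi$ on each component of a smooth closed surface. By Theorem 1,
$$\mathcal E(\sigma)\ge10\pi/3\qquad\text{for all }\sigma\in\mathcal A\setminus\{0\}.\tag{20}$$
Round spheres attain equality.

Conversely, if equality holds, the approximating surfaces of Theorem 1 are eventually connected and satisfy $\|L^\circ\|_{L^2}\to0$. By De Lellis and Müller [DM], a closed connected surface of area $4\pi$ with small $\|L^\circ\|_{L^2}$ has a parametrization over $\mathbb S^2$ within $C\|L^\circ\|_{L^2}$ of a translate of the identity in $W^{2,2}$. So $\sigma$ is the area measure of a round sphere.

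Theorem 3(b) gives $\limsup_{\varepsilon\to0}\inf\mathcal G_\varepsilon\le20\pi/3$. Consider any sequence with $\limsup\mathcal G_{\varepsilon_j}(U_j,V_j)\le20\pi/3$, and the tame sequence of Proposition 11. We must exclude loss of mass.

For a smooth domain $D\subset S_j$, Stokes' theorem gives
$$\Big|\int_D\nu_j\,d\mu_j\Big|=\tfrac12\Big|\oint_{\partial D}x\times dx\Big|\le\mathcal H^1(\partial D)^2.$$
The left side is also at most $\mu_j(D)$, hence at most $\mu_j(D)^{1/2}\mathcal H^1(\partial D)$. Apply this to the superlevel sets of the positive and negative parts of a smooth function $F$. The coarea formula yields
$$\Big|\int F\nu_j\,d\mu_j\Big|\le\mu_j(\operatorname{spt}F)^{1/2}\int|\nabla_{S_j}F|\,d\mu_j.$$

Let $\zeta_q=\zeta(\cdot-q)$, $q\in\mathbb Z^3$, be a smooth partition of unity with $\operatorname{spt}\zeta\subset B_1$. By approximation, the last inequality applies to the components of $\zeta_q\theta_j$. Summing and using tameness, we find for arbitrary sets $I_j\subset\mathbb Z^3$ that
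$$\sum_{q\in I_j}\int\zeta_q\,d\mu_j\le C\sup_{q\in I_j}\mu_j(B_1(q))^{1/2}+o(1).\tag{21}$$

Take $I_j=\mathbb Z^3$ and recall that $\mu_j(\mathbb R^3)\to M$. After translations and along a subsequence, $\mu_j\rightharpoonup\mu\ne0$. By Proposition 5 and Corollary 7, $\mu/2\in\mathcal A$. So (20) gives $\mathcal E(\mu)\ge20\pi/3$.

Suppose that $\mu(\mathbb R^3)<M$. Apply (21) with $I_j=\{|q|\ge R_j\}$, where $R_j\to\infty$ sufficiently slowly. This gives a second nonzero limit, along translations tending to infinity. The local lower bound in Proposition 5 then forces the energy to be at least $40\pi/3$ in the limit, a contradiction.

So $\mu$ has mass $M$, the convergence is narrow, and $\mathcal E(\mu)=20\pi/3$. Thus $\mu/2$ is a round sphere of area $M/2$. Since this argument applies to every subsequence, both assertions follow. ∎
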